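\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\SU}{\mathrm{SU}}

\title{Pseudorandom Unitaries Beyond the Birthday Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study unitary matrices of size $N=2^n$ which are computed by small quantum circuits from a secret random function, and ask for how many queries they can pass for Haar distributed. Security proofs for efficient constructions have so far ended at or below the birthday bound $\sqrt N$. For every $1\le K\le N$ we construct circuits of size $K\,\mathrm{poly}(n)$ which withstand $KN$ adaptive queries to the unitary, its inverse, its conjugate and its transpose. Against $N^{1-\eta}$ queries, $O(1/\eta)$ layers of random phases, random permutations and Hadamard transforms suffice. The proof reduces security to a norm bound for the submatrices of a matrix generated by a random unimodular window.
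\end{abstract}

\section{Introduction}

A Haar distributed unitary on $n$ qubits is the standard model of a generic quantum evolution, but exponentially many gates are needed to implement it. Ji, Liu and Song \cite{JLS} therefore introduced pseudorandom unitaries, which have small circuits and are nevertheless hard to tell from Haar distributed ones. Such a unitary is usually obtained in two stages. One first designs a circuit which calls a secret, uniformly random Boolean function and is secure against computationally unbounded adversaries making few queries. The random function is then replaced by a pseudorandom one.

The second stage can be made as secure as desired by lengthening the key. The first stage imposes a limit on the number of queries which depends on the dimension $N=2^n$. The standard arguments discard the event that two queries collide in the computational basis, and so they cannot pass the birthday bound of about $\sqrt N$ queries. This paper is concerned with the problem of whether an efficient construction can pass it.

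We work with the strongest of the usual query models \cite{SMLBH}. For an $N\times N$ matrix $U$ put
\[
\mathcal O(U)=(I\oplus U\oplus U^*\oplus\overline U\oplus U^T)\otimes I ,
\]
where the last factor acts on a work space of arbitrary dimension. An \emph{adversary with $t$ queries} consists of a unit vector $\psi$ and contractions $A_1,\dots,A_t$, and it accepts $U$ with probability
\begin{equation}\label{eq:accept}
p(U)=\|A_t\mathcal O(U)A_{t-1}\cdots A_1\mathcal O(U)\psi\|^2 .
\end{equation}
This covers adaptive and controlled queries of all four types. The \emph{advantage} of the adversary against a random unitary $U$ is $|\E\,p(U)-\int p|$, where the integral is taken with respect to the Haar probability measure on $\UU(N)$. As in the polynomial method \cite{BBCMW}, we will use that $p$ is a \emph{polynomial of degree at most $2t$}, by which we always mean the total degree in the entries of $U$ and $\overline U$.

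We pursue three related objectives, each for $t$ far above $\sqrt N$.

\medskip\noindent{\bf Objective 1.} Construct a small circuit, calling a secret random function, against which every adversary with $t$ queries has negligible advantage. All gates are counted, not only the calls to the function.

\medskip\noindent{\bf Objective 2.} Achieve the same with a short key, against adversaries of bounded size.

\medskip\noindent{\bf Objective 3.} Reproduce the Haar moments of degree $2t$ up to a small relative error, that is, construct an approximate unitary $t$-design \cite{BHH}, from few random layers.

\medskip
For parallel queries to $U$ alone, security was first proved in \cite{MPSY,CBBDHX}. The basic results on adaptive queries are due to Ma and Huang \cite{MH}.

\begin{theorem}\label{thm:known}
Let $\Sigma$ be a random permutation matrix, $D$ a random diagonal matrix and $C,C'$ random Clifford unitaries, all independent and uniformly distributed.
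\begin{itemize}
\item[(a)] If the diagonal entries of $D$ are signs, then $t$ adaptive queries to $U=\Sigma DC$ give advantage $O(t^2/N)$.
\item[(b)] If they are third roots of unity, then $t$ adaptive queries to $U=C'\Sigma DC$ and to $U^*$ give advantage $O(t^2/N^{1/8})$.
\end{itemize}
\end{theorem}

Conjugate and transposed queries were added in \cite{SMLBH}. Gulati, Khurana and Tomer \cite{GKT} recently proved a conjecture from \cite{JLS} by showing that five layers of random phases, separated by Hadamard transforms, are secure under all four query types. Such alternating products had been studied as designs in \cite{NHKW}. Brakerski, Ozer and Silberstein \cite{BOS} reach the birthday scale for all four types, provided that the queries are made in parallel.

Closest to our approach is the work of Huang, Ramkumar and Wright \cite{HRW}. Besides proving an impossibility result for unitary synthesis from a random oracle, they interlace random phases with fixed unitaries, estimate the resulting product of projections in each irreducible representation, and sum over the representations. Our Section~\ref{sec:almost} has the same outline. Their fixed unitaries are not efficiently implemented. They mention, as an unverified possibility, that an efficient choice might be secure against $O(\sqrt N)$ queries, and point out that this would already improve considerably on \cite{MH}. To our knowledge, no efficient construction has been proved secure beyond $\sqrt N\,\mathrm{poly}(n)$ queries.

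We will reach $N\,\mathrm{poly}(n)$ queries with an idea from sparse recovery, where a square root barrier occurs as well. For a Gabor system in $\C^N$, estimates based on single inner products stop at sparsity $\sqrt N$. Pfander and Rauhut \cite{PR} reached sparsity $N/\log N$ by taking a random unimodular window and estimating norms of submatrices. In their moment computation the random phases force the indices to be matched, and subtracting the identity rules out the trivial matches, so that at most half of the indices remain free. We use both parts of this idea. A random unimodular window supplies a fixed, efficient unitary whose submatrices have small norm. Random phases and permutations force the indices of a tensor to be matched, and removing its traces halves the number of free indices. After this halving, the norm of the submatrices outweighs their number.

Section~\ref{sec:results} contains the construction and the main results, Theorems~\ref{thm:rounds} and~\ref{thm:main}. The central estimate is proved in Section~\ref{sec:decay}. In Section~\ref{sec:almost} we derive Theorem~\ref{thm:rounds}, which allows almost $N$ queries, and in Section~\ref{sec:beyond} we derive Theorem~\ref{thm:main}, which allows more than $N$.

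We write $\|\cdot\|$ for the Euclidean norm and the corresponding operator norm, $[N]=\{1,\dots,N\}$, and $A_{S,T}$ for the submatrix of $A$ with rows in $S$ and columns in $T$. Logarithms are natural unless a base is shown. The constants $C,C_0,c_0,n_0$ and those implied by $O(\cdot)$ are absolute.

\section{Statement of Results}\label{sec:results}

Let $F$ be the unitary Fourier matrix of an Abelian group of order $N\ge2$. For the group $\Z_2^n$ it consists of one Hadamard gate on each qubit. Let $g=N^{-1/2}(\xi_1,\dots,\xi_N)$ be a window with independent uniform signs $\xi_q$, and set
\begin{equation}\label{eq:H}
H_g=F^*\diag(\xi_1,\dots,\xi_N)\,F .
\end{equation}
The columns of this unitary matrix are the modulations of $g$, written in the Fourier basis. It is a random convolution of the kind used in \cite{Rom}.

Let $\mathcal M$ be the finite group of all monomial matrices $D\Sigma$, where $\Sigma$ is a permutation matrix and $D$ is diagonal with $N$-th roots of unity on the diagonal. For independent, uniformly distributed $M_0,\dots,M_k\in\mathcal M$, independent of $g$, we consider
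\begin{equation}\label{eq:U}
U=M_kH_gM_{k-1}H_g\cdots M_1H_gM_0 .
\end{equation}

\begin{theorem}\label{thm:rounds}
Let $\varepsilon,\delta\in(0,1)$ and $L=C_0(\log^4N+\log(1/\delta))$. Suppose that $t,k\in\N$ satisfy
\begin{equation}\label{eq:cond}
\gamma:=\frac{300L^4t}{N}<1\qquad\text{and}\qquad k\ge\frac{4\log(2N^4/\varepsilon)}{\log(1/\gamma)} .
\end{equation}
Then with probability at least $1-\delta$ the window $g$ is such that
\begin{equation}\label{eq:relative}
\Big|\E\,p(U)-\int p\,\Big|\le\varepsilon\int|p|
\end{equation}
for all polynomials $p$ of degree at most $2t$. Here the expectation is over $M_0,\dots,M_k$. In particular, every adversary with $t$ queries has advantage at most $\varepsilon+\delta$ against $U$.
\end{theorem}

\begin{remark}
Take $\varepsilon=\delta=1/N$. For fixed $\eta\in(0,1)$ and large $N$, condition \eqref{eq:cond} holds with
\[
t\le N^{1-\eta}\qquad\text{and}\qquad k=\lceil21/\eta\rceil .
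\]
With $k=O(\log N)$ one may take $t$ of order $N/\log^{16}N$. Applied to $p=|q|^2$ with $q$ of degree at most $t$, inequality \eqref{eq:relative} shows that for a good window $U$ is a $t$-design with relative error $\varepsilon$, also for moments which mix $U$ and $\overline U$. This meets Objective~3.
\end{remark}

By running \eqref{eq:U} in a larger dimension and compressing the result, we can remove the logarithmic loss and exceed $N$ queries. Circuits consist of one- and two-qubit gates and of oracle gates $|x,y\rangle\mapsto|x,y\oplus f(x)\rangle$. A circuit $\mathcal C$ with ancillas \emph{implements $U$ with error $\eta$} if $\|\mathcal C(|0\rangle\otimes v)-|0\rangle\otimes Uv\|\le\eta$ for all unit vectors $v$.

\begin{theorem}\label{thm:main}
Let $N=2^n$ with $n\ge n_0$, and let $K,\lambda$ be integers with $1\le K\le N$ and $n\le\lambda\le\sqrt N$. There are unitaries $U_f\in\UU(N)$, indexed by the Boolean functions $f$ on $O(\lambda)$ bits, with the following properties.
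\begin{itemize}
\item[(a)] A single oracle circuit of size $K\lambda^{O(1)}$, computable in time $(K\lambda)^{O(1)}$, implements $U_f$ with error $2^{-4\lambda}$ for every $f$.
\item[(b)] If $f$ is uniformly random, then every adversary with $KN$ queries has advantage at most $2^{-\lambda}$ against $U_f$.
\end{itemize}
\end{theorem}

Thus Objective~1 is met by circuits of polynomial size for $t=n^c\,2^n$, with any fixed $c$.

\begin{remark}
Objective~2 follows by the usual reduction. The circuit can be inverted, conjugated and controlled gate by gate. Hence an adversary of size $2^{O(\lambda)}$ with $KN$ queries can be simulated, up to an error $2^{-\lambda}$, by a circuit of size $2^{O(\lambda)}$ which queries $f$. If $f$ is drawn from a keyed family which such circuits distinguish from random with advantage at most $2^{-\lambda}$, then the advantage against $U_f$ is at most $3\cdot2^{-\lambda}$. Subexponentially quantum-secure pseudorandom functions provide such a family with key length and evaluation time $\lambda^{O(1)}$.
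\end{remark}

We have not optimized the powers of $\log N$ and $\lambda$. Note also that the circuit size grows linearly in $t/N$. Theorem~\ref{thm:main} therefore does not give circuits of polynomial size which withstand $N^{1+\eta}$ queries.

\section{Small submatrices and traceless tensors}\label{sec:decay}

Only the following property of $H_g$ will be needed.

\begin{definition}
Let $L\ge1$. A unitary $H\in\UU(N)$ is \emph{$L$-flat} if $\|H_{S,T}\|^2\le Lr/N$ for all $r\in[N]$ and all $S,T\subset[N]$ with $|S|,|T|\le r$.
\end{definition}

Consider the representation $\rho_{a,b}(U)=U^{\otimes a}\otimes\overline U^{\otimes b}$ of $\UU(N)$. Its vectors are functions on tuples in $[N]^a\times[N]^b$. We call the first $a$ positions of a tuple \emph{upper} and the others \emph{lower}. A \emph{partial trace} sets the entries at one upper and one lower position equal and sums over their common value. Each partial trace intertwines $\rho_{a,b}$ with $\rho_{a-1,b-1}$. Therefore the space $\mathcal T_{a,b}$ of \emph{traceless} tensors, on which all partial traces vanish, is invariant under $\UU(N)$.

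Throughout this section $1\le r\le N/4$ and $\rho=\rho_{r,r}$. For $M$ uniform in $\mathcal M$, the operator $P=\E\,\rho(M)$ is the orthogonal projection onto the tensors fixed by $\mathcal M$.

\begin{theorem}\label{thm:decay}
If $H$ is $L$-flat and $1\le r\le N/4$, then
\[
\big\|P\rho(H)P\,|_{\mathcal T_{r,r}}\big\|\le\Big(\frac{300L^4r}{N}\Big)^{r/4}.
\]
\end{theorem}

The exponent is proportional to $r$, as is the logarithm of the dimension of $\rho$. This is the reason why the number of rounds in Theorem~\ref{thm:rounds} need not be proportional to $t$.

\subsection{Removal of lone pairs}

A tuple in $[N]^r\times[N]^r$ is \emph{balanced} if every value occurs equally often in upper and in lower positions. Its \emph{pattern} $\alpha$ is the partition of the $2r$ positions into classes of equal entries. For a balanced tuple each class $B$ has $\nu_B\ge1$ upper and $\nu_B$ lower positions, and $\sum_B\nu_B=r$. We call $B$ a \emph{lone pair} if $\nu_B=1$. A balanced tuple takes at most $r$ distinct values, and at most $\lfloor r/2\rfloor$ if it has no lone pair. Lone pairs correspond to the cycles of length one which are excluded in \cite{PR}.

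Let $\mathcal I$ be the space of traceless tensors fixed by $\mathcal M$, and let $Q$ be the coordinate projection onto the balanced tuples without lone pairs.

\begin{lemma}\label{lem:lone}
Every $v\in\mathcal I$ is supported on balanced tuples and satisfies $\|v\|^2\le e^r\|Qv\|^2$.
\end{lemma}

\begin{proof}
The matrix $\diag(\omega_1,\dots,\omega_N)$ multiplies the coordinate of a tuple by $\prod_x\omega_x^{d_x}$, where $d_x$ is the number of upper minus the number of lower occurrences of $x$. Since $|d_x|<N$, invariance under all choices of $N$-th roots of unity forces $v$ to vanish on unbalanced tuples. By invariance under permutation matrices, the value of $v$ at a balanced tuple depends only on the pattern $\alpha$, and we denote it by $v(\alpha)$. If $\alpha$ has $s$ classes, then its tuples contribute
\[
m(\alpha)=N(N-1)\cdots(N-s+1)\,|v(\alpha)|^2
\]
to $\|v\|^2$. Let $m_j$ be the sum of $m(\alpha)$ over the balanced patterns with exactly $j$ lone pairs, and put $m_{-1}=0$. Then $\|v\|^2=\sum_jm_j$ and $\|Qv\|^2=m_0$.

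\medskip\noindent{\it Step 1.}
Let $\alpha$ have $s$ classes, among them a lone pair $E$. For another class $B$, let $\alpha_{E,B}$ be the pattern obtained by merging $E$ with $B$. Take a tuple with pattern $\alpha$ and let the common entry at the two positions of $E$ run through $[N]$. The pattern $\alpha$ occurs $N-s+1$ times and each $\alpha_{E,B}$ occurs once. Since $v$ is traceless,
\[
(N-s+1)\,v(\alpha)=-\sum_{B\ne E}v(\alpha_{E,B}).
\]
We have $\sum_{B\ne E}(\nu_B+1)\le2r$. The Cauchy--Schwarz inequality with the weights $\nu_B+1$ gives
\[
(N-s+1)^2|v(\alpha)|^2\le2r\sum_{B\ne E}\frac{|v(\alpha_{E,B})|^2}{\nu_B+1}.
\]
As $\alpha_{E,B}$ has $s-1$ classes and $s\le r$, it follows that
\begin{equation}\label{eq:merge}
m(\alpha)\le\frac{2r}{N-r}\sum_{B\ne E}\frac{m(\alpha_{E,B})}{\nu_B+1}.
\end{equation}

\noindent{\it Step 2.}
Fix $j\ge1$ and sum \eqref{eq:merge} over all $\alpha$ with $j$ lone pairs and over the $j$ choices of $E$. On the left we obtain $jm_j$. A pattern $\beta=\alpha_{E,B}$ on the right has $j-1$ or $j-2$ lone pairs. The triple $(\alpha,E,B)$ is determined by $\beta$, its class $B'=B\cup E$, and the pair $E\subset B'$. Given $\beta$ and $B'$, there are at most $\nu_{B'}^2$ choices of $E$, each carrying the factor $1/(\nu_B+1)=1/\nu_{B'}$. These factors add up to at most $\sum_{B'}\nu_{B'}=r$ for each $\beta$. Hence
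\[
jm_j\le\theta\,(m_{j-1}+m_{j-2}),\qquad\theta=\frac{2r^2}{N-r}.
\]
The Taylor coefficients $a_j$ of $\exp(\theta(z+z^2/2))$ satisfy this recursion with equality, and $a_0=1$. By induction $m_j\le a_jm_0$. Therefore $\|v\|^2\le e^{3\theta/2}m_0$, and $3\theta/2\le r$ because $r\le N/4$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}

Since $P$ maps $\mathcal T_{r,r}$ onto $\mathcal I$, it suffices to estimate $\langle\rho(H)v,u\rangle$ for unit vectors $u,v\in\mathcal I$. For $r=1$ we have $Q=0$, so that $\mathcal I=\{0\}$ by Lemma~\ref{lem:lone}. Assume $r\ge2$.

We first replace $v$ by a tensor without lone pairs. Let $\Pi$ be the orthogonal projection onto $\mathcal T_{r,r}$. It commutes with $\rho(\UU(N))$, and $Q$ commutes with $\rho(\mathcal M)$. Hence $A=\Pi Q|_{\mathcal I}$ maps $\mathcal I$ into itself. For $z\in\mathcal I$, Lemma~\ref{lem:lone} gives
\[
\langle Az,z\rangle=\|Qz\|^2\ge e^{-r}\|z\|^2 ,
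\]
so $A$ is positive definite with $\|A^{-1}\|\le e^r$. The tensor $w=QA^{-1}v$ satisfies
\[
\Pi w=v\qquad\text{and}\qquad\|w\|^2=\langle v,A^{-1}v\rangle\le e^r .
\]
Because $\Pi u=u$, we obtain
\begin{equation}\label{eq:replace}
\langle\rho(H)v,u\rangle=\langle\Pi\rho(H)w,u\rangle=\langle\rho(H)w,u\rangle .
\end{equation}

Next we sort the tuples by their values. Assign to each tuple in the support of $u$ one set $S\subset[N]$ of size $r$ containing all its entries. Assign to each tuple in the support of $w$ one such set $T$ of size $\lfloor r/2\rfloor$. This yields orthogonal decompositions $u=\sum_Su_S$ and $w=\sum_Tw_T$, with $u_S$ supported on $S^{2r}$ and $w_T$ on $T^{2r}$. The corresponding submatrix of $\rho(H)$ is $(H_{S,T})^{\otimes r}\otimes(\overline{H_{S,T}})^{\otimes r}$, whose norm is $\|H_{S,T}\|^{2r}\le(Lr/N)^r$. By \eqref{eq:replace} and the Cauchy--Schwarz inequality,
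\begin{align*}
|\langle\rho(H)v,u\rangle|
&\le\Big(\frac{Lr}N\Big)^r\sum_S\|u_S\|\sum_T\|w_T\|
\le\Big(\frac{Lr}N\Big)^r\binom Nr^{1/2}\binom N{\lfloor r/2\rfloor}^{1/2}e^{r/2}\\
&\le\Big(\frac{Lr}N\Big)^r\Big(\frac{eN}r\Big)^{r/2}\Big(\frac{2eN}r\Big)^{r/4}e^{r/2}
=\Big(\frac{2e^5L^4r}N\Big)^{r/4}.
\end{align*}
Here we used that $\binom Ns\le(eN/s)^s$ and that the right hand side of this inequality increases in $s\in(0,N]$. Since $2e^5<300$, the theorem follows. \qed

\section{Security against almost $N$ queries}\label{sec:almost}

The estimates of \cite{PR} concern one submatrix at a time. To treat all submatrices of $H_g$ at once we use an inequality of Rudelson and Vershynin \cite{RV}; see also \cite[Section 8]{Rau}. Write $\|A\|_{(s)}=\max_{|S|\le s}\|A_{S,S}\|$. If $2\le s\le N$ and the entries of $x_1,\dots,x_N\in\C^N$ have modulus at most one, then for independent uniform signs $\xi_q$,
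\begin{equation}\label{eq:RV}
\E\Big\|\sum_q\xi_qx_qx_q^*\Big\|_{(s)}\le C\sqrt s\,\log^2N\,\Big\|\sum_qx_qx_q^*\Big\|_{(s)}^{1/2}.
\end{equation}
The following consequence is standard.

\begin{lemma}\label{lem:flat}
With probability at least $1-\delta$, the matrix $H_g$ is $L$-flat for $L=C_0(\log^4N+\log(1/\delta))$.
\end{lemma}

\begin{proof}
Let $x_q$ be the columns of $\sqrt NF^*$. Then $\sum_qx_qx_q^*=NI$ and $\sum_q\xi_qx_qx_q^*=NH_g$. By \eqref{eq:RV}, the variable $Z_s=\|H_g\|_{(s)}$ satisfies $\E Z_s\le C\sqrt{s/N}\log^2N$. As $H_g$ is self-adjoint,
\[
Z_s=\sup_v\Big|\sum_q\xi_q|(Fv)_q|^2\Big| ,
\]
where $v$ runs through the unit vectors with at most $s$ non-zero entries. For such $v$ we have $|(Fv)_q|^2\le s/N$, and so $\sum_q|(Fv)_q|^4\le s/N$. Thus $Z_s$ is a convex function of $\xi$ with Lipschitz constant at most $\sqrt{s/N}$. The concentration inequality for convex Lipschitz functions of independent variables in $[-1,1]$ \cite[Theorem 6.10]{BLM} yields
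\[
\P\big(Z_s>\E Z_s+y\sqrt{s/N}\big)\le e^{-y^2/8},\qquad y>0 .
\]
Take $y^2=8\log(N/\delta)$ and a union bound over $2\le s\le N$. If $|S|,|T|\le r$, then $H_{S,T}$ is a submatrix of $H_{S\cup T,S\cup T}$ for $H=H_g$, and its norm is at most $Z_{\min(2r,N)}$. The claim follows for $C_0$ large enough.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rounds}}

Fix a window for which $H_g$ is $L$-flat. Note that $\gamma<1$ implies $t<N/4$. We use the Fourier method for random walks on groups \cite{DS}; compare also \cite{HRW}.

Let $\mathcal R$ be the set of equivalence classes of irreducible representations of $\UU(N)$ which occur in some $\rho_{a,b}$ with $a+b\le2t$, and let $d_\pi$ be the dimension of $\pi$. A polynomial $p$ of degree at most $2t$ is a linear combination of matrix coefficients of these representations. By Schur orthogonality,
\[
p(U)=\sum_{\pi\in\mathcal R}d_\pi\Tr\big(\widehat p(\pi)\pi(U)\big),\qquad\widehat p(\pi)=\int p(V)\pi(V)^*\,dV .
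\]
The trivial representation contributes $\int p$, and $\|\widehat p(\pi)\|\le\int|p|$ for every $\pi$. Therefore
\begin{equation}\label{eq:fourier}
\Big|\E\,p(U)-\int p\,\Big|\le\Big(\int|p|\Big)\sum_{\pi\in\mathcal R,\ \pi\ne1}d_\pi^2\,\|\E\,\pi(U)\| .
\end{equation}

Given a non-trivial $\pi\in\mathcal R$, choose $(a,b)$ with minimal sum such that $\pi$ occurs in $\rho_{a,b}$. Then $1\le a+b\le2t$. By minimality and Schur's lemma, every partial trace vanishes on a copy of $\pi$ in $\rho_{a,b}$, so this copy lies in $\mathcal T_{a,b}$.

If $a\ne b$, then the scalar matrix $e^{2\pi i/N}I\in\mathcal M$ acts in $\rho_{a,b}$ by a scalar different from one, because $0<|a-b|<N$. Hence $\E\,\pi(M_0)=0$ and $\E\,\pi(U)=0$.

If $a=b=r$, then $1\le r\le t$, and independence gives $\E\,\rho_{r,r}(U)=(P\rho_{r,r}(H_g)P)^k$. Theorem~\ref{thm:decay} shows that $\|\E\,\pi(U)\|\le\gamma^{kr/4}$. The matrix coefficients of inequivalent irreducible representations are linearly independent, and $\rho_{r,r}$ has $N^{4r}$ matrix coefficients. Hence the numbers $d_\pi^2$ belonging to a given $r$ add up to at most $N^{4r}$. By \eqref{eq:cond}, the sum in \eqref{eq:fourier} is at most
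\[
\sum_{r=1}^t\big(N^4\gamma^{k/4}\big)^r\le\sum_{r\ge1}(\varepsilon/2)^r\le\varepsilon .
\]
This proves \eqref{eq:relative}. An acceptance probability \eqref{eq:accept} takes values in $[0,1]$ on $\UU(N)$. By Lemma~\ref{lem:flat}, the remaining windows therefore add at most $\delta$ to the advantage. \qed

\begin{remark}
The window is needed for \eqref{eq:relative}. Consider $\Z_2^n$ with $n$ even, and replace $H_g$ by $F$ in \eqref{eq:U}. The normalized indicator function $\varphi$ of the subgroup $\{(x,x):x\in\Z_2^{n/2}\}$ satisfies $F\varphi=\varphi$, and $\P(M_j\varphi=\varphi)\ge N^{-2\sqrt N}$. For $p(U)=|\langle U\varphi,\varphi\rangle|^{2t}$ and $t\le N/2$ this gives
\[
\E\,p(U)\ge N^{-2(k+1)\sqrt N},\qquad\text{whereas}\qquad\int p=\binom{N+t-1}t^{-1}\le2^{-t}.
\]
So \eqref{eq:relative} fails for $2n(k+1)\sqrt N+1\le t\le N/2$. The obstruction is the Dirac comb familiar from sparse recovery.
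\end{remark}

\section{Security against more than $N$ queries}\label{sec:beyond}

In dimension $bN$, Theorem~\ref{thm:rounds} allows almost $bN$ queries. We will show that about $\sqrt b$ queries to a Haar distributed unitary in this dimension suffice to simulate one query in dimension $N$, which leaves a gain of about $\sqrt b$. A rectangular corner of the large unitary determines a random reflection of $\C^N$, and a product of few such reflections is nearly Haar distributed.

\subsection{Products of random reflections}

Let $N=2h$. By a \emph{random reflection} we mean the operator which equals $1$ on a uniformly distributed $h$-dimensional subspace of $\C^N$ and $-1$ on its orthogonal complement. If $h$ is even, it is uniformly distributed on the conjugacy class of $R_0=\diag(I_h,-I_h)$ in $\SU(N)$.

\begin{lemma}\label{lem:reflections}
Let $N\ge8$ be divisible by four and let $m\ge16$. The law of a product of $m$ independent random reflections has total variation distance at most $e^3N^{4-m/4}$ from the Haar measure on $\SU(N)$.
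\end{lemma}

\begin{proof}
The irreducible representations of $\SU(N)$ are indexed by the integer sequences $\ell_1>\dots>\ell_N=0$, the trivial one by $\ell^0=(N-1,\dots,1,0)$. With $\Delta(x)=\prod_{i<j}|x_i-x_j|$, Weyl's formulas for the character and the dimension read
\[
\chi_\ell(\diag(z))=\frac{\det(z_i^{\ell_j})}{\det(z_i^{\ell^0_j})},\qquad d_\ell=\frac{\Delta(\ell)}{\Delta(\ell^0)} .
\]
Every non-trivial irreducible representation has $d_\ell\ge N$.

\medskip\noindent{\it Step 1.}
We show that $|\chi_\ell(R_0)|\le d_\ell^{3/4}$ for $\ell\ne\ell^0$, starting from a factorization which goes back to Littlewood \cite{Lit}. Put $z=(y_1,\dots,y_h,-y_1,\dots,-y_h)$ and replace rows $i$ and $i+h$ of both determinants by their sum and difference. The numerator vanishes unless $\ell$ has $h$ even entries $u_1,\dots,u_h$ and $h$ odd entries $v_1,\dots,v_h$. In that case both determinants split into two blocks. Letting all $y_i\to1$ we obtain
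\[
|\chi_\ell(R_0)|=\frac{\Delta(u)\Delta(v)}{\Delta(u^0)\Delta(v^0)},
\]
where $u^0=(0,2,\dots,2h-2)$ and $v^0=(1,3,\dots,2h-1)$. By Cauchy's determinant formula,
\[
\kappa(u,v):=\Big|\det\Big(\frac2{\pi(u_i-v_j)}\Big)\Big|=\Big(\frac2\pi\Big)^h\frac{\Delta(u)\Delta(v)}{\prod_{i,j}|u_i-v_j|}.
\]
Since $\Delta(\ell)=\Delta(u)\Delta(v)\prod_{i,j}|u_i-v_j|$, it follows that
\begin{equation}\label{eq:ratio}
\frac{|\chi_\ell(R_0)|^2}{d_\ell}=\frac{\kappa(u,v)}{\kappa(u^0,v^0)} .
\end{equation}
The exponentials with even frequencies are orthonormal in $L^2([0,\pi],dx/\pi)$, and so are those with odd frequencies. Up to a common unimodular factor, the numbers $2/(\pi(u_i-v_j))$ are inner products between these two systems. They therefore form a contraction, and $\kappa(u,v)\le1$.

Write $\kappa_h=\kappa(u^0,v^0)$ and $\kappa_0=1$. By Wallis' product, for $i\ge0$,
\[
\frac{\kappa_{i+1}}{\kappa_i}=\frac2\pi\prod_{j=1}^i\frac{4j^2}{4j^2-1}=\prod_{j>i}\Big(1+\frac1{4j^2-1}\Big)^{-1}\ge\exp\Big(-\frac1{4i+2}\Big).
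\]
As $\sum_{i=0}^{h-1}(4i+2)^{-1}\le\frac12+\frac14\log N$, we get $\kappa_h\ge e^{-1/2}N^{-1/4}\ge N^{-1/2}$. Now \eqref{eq:ratio} gives $|\chi_\ell(R_0)|^2\le\sqrt N\,d_\ell\le d_\ell^{3/2}$.

\medskip\noindent{\it Step 2.}
We show that $\sum_\ell d_\ell^{-2}\le e^3$. Bounds of this kind are known \cite{GLM}, and we include the short argument. The gaps $a_q=\ell_q-\ell_{q+1}$, $1\le q<N$, range freely over the positive integers. By the inequality of arithmetic and geometric means,
\[
d_\ell=\prod_{i<j}\frac{a_i+\dots+a_{j-1}}{j-i}\ge\prod_{i<j}\prod_{q=i}^{j-1}a_q^{1/(j-i)}\ge\prod_{q=1}^{N-1}a_q^{\log N}.
\]
The last inequality holds because, for each $q$, every difference $1,\dots,N-1$ occurs as $j-i$ with $i\le q<j$. For $x\ge2$ we have $\sum_{a\ge1}a^{-x}\le1+3\cdot2^{-x}$. With $x=2\log N$ this gives $\sum_\ell d_\ell^{-2}\le(1+3/N)^{N-1}\le e^3$.

\medskip\noindent{\it Step 3.}
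By Schur's lemma, the mean of a random reflection in the representation $\ell$ is the scalar $\chi_\ell(R_0)/d_\ell$. The law of the product therefore has the Fourier series $\sum_\ell d_\ell(\chi_\ell(R_0)/d_\ell)^m\,\overline{\chi_\ell}$. The supremum norms of its non-constant terms add up to at most
\[
\sum_{\ell\ne\ell^0}d_\ell^{\,2-m/4}\le N^{4-m/4}\sum_\ell d_\ell^{-2}\le e^3N^{4-m/4}.
\]
So the series converges uniformly to a density which differs from $1$ by at most this amount.
\end{proof}

\subsection{Estimate of a smallest singular value}

For $W\in\UU(bN)$, with $N=2h$ and $b\in\N$, let $A(W)$ be the upper left corner of $W$ of size $N\times h$.

\begin{lemma}\label{lem:corner}
There is a constant $c_0\in(0,1)$ with the following property. If $W$ is Haar distributed, then the range of $A(W)$ is a uniformly distributed $h$-dimensional subspace of $\C^N$, and with probability at least $1-3e^{-N}$ all $h$ singular values of $A(W)$ are at least $c_0/\sqrt b$.
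\end{lemma}

\begin{proof}
Let $\Gamma$ be a $bN\times h$ matrix with independent standard complex Gaussian entries, and let $\Gamma_1$ consist of its first $N$ rows. Then $A(W)$ has the law of $\Gamma_1(\Gamma^*\Gamma)^{-1/2}$, which proves the first claim.

By the standard norm estimate for Gaussian matrices, $\|\Gamma\|\le C\sqrt{bN}$ and $\|\Gamma_1\|\le C\sqrt N$ outside an event of probability $2e^{-N}$, where we may take $C\ge1$. For a unit vector $v$ and $0<a<1$, the variable $\|\Gamma_1v\|^2$ has a Gamma distribution with parameter $N$, so
\[
\P(\|\Gamma_1v\|^2\le aN)\le(aN)^N/N!\le(ea)^N .
\]
The unit sphere of $\C^h$ has a net of radius $\sqrt a/(2C)$ with at most $(6C/\sqrt a)^N$ points. Choose the constant $a$ so that $6Ce\sqrt a\le1/e$. Outside a further event of probability $e^{-N}$, we then have $\|\Gamma_1v\|\ge\sqrt{aN}$ on the net, and hence $\|\Gamma_1v\|\ge\sqrt{aN}/2$ on the sphere. The singular values of $\Gamma_1(\Gamma^*\Gamma)^{-1/2}$ are then at least $\sqrt a/(2C\sqrt b)$.
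\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $b$ be the smallest power of two with $b\ge K^2\lambda^{38}$, and put
\[
t=KN,\qquad\delta=2^{-5\lambda},\qquad\sigma=c_0/\sqrt b .
\]
For $n_0$ large we have $bN\le2^{4\lambda}$ and $t\lambda\delta\le2^{-2\lambda}$. We first work with uniformly random permutations and introduce the function $f$ in the last step.

\medskip\noindent{\it Step 1. The construction.}
Let $s=\lceil\sigma^{-1}\log(2/\delta)\rceil=O(\lambda\sqrt b)$, and let $T_s$ be the Chebyshev polynomial of degree $s$. As in \cite{LT} we use the even polynomial
\[
\phi(x)=T_s\Big(\frac{1+\sigma^2-2x^2}{1-\sigma^2}\Big)\Big/\,T_s\Big(\frac{1+\sigma^2}{1-\sigma^2}\Big).
\]
Its denominator is at least $\frac12\big(\frac{1+\sigma}{1-\sigma}\big)^s\ge\frac12e^{2s\sigma}\ge1/\delta$. Hence $\phi(0)=1$, $|\phi|\le1$ on $[-1,1]$, and $|\phi|\le\delta$ on $[\sigma,1]$. For $W\in\UU(bN)$ and $A=A(W)$ define
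\[
B(W)=\phi\big(\sqrt{AA^*}\big),\qquad R(W)=\exp(i\pi B(W))\in\UU(N).
\]
The matrix $B(W)$ is a self-adjoint contraction, and its entries are polynomials of degree at most $2s$ in $W$. Truncating the exponential series at a suitable order $J=O(\lambda)$ yields a matrix $\widetilde R(W)$ whose entries have degree at most $2sJ$ and which satisfies $\|\widetilde R(W)-R(W)\|\le\delta$ for all unitary $W$.

We will apply Theorem~\ref{thm:rounds} to the group $\Z_2^{\log_2(bN)}$, with $\varepsilon=\delta$ and with $t'=2sJt$ in place of $t$. Here $L=O(\lambda^4)$, so
\[
\gamma=\frac{300L^4t'}{bN}=O\Big(\frac{\lambda^{18}K}{\sqrt b}\Big)=O(1/\lambda).
\]
Thus $\gamma\le1/2$ for $n_0$ large, and \eqref{eq:cond} holds for some $k=O(\lambda)$. Let $W_1,\dots,W_\lambda\in\UU(bN)$ be of the form \eqref{eq:U}, with a common random window and independent monomial factors. With an independent, uniformly distributed $4N^2$-th root of unity $\zeta$ we set
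\begin{equation}\label{eq:final}
U=\zeta\,R(W_1)\cdots R(W_\lambda).
\end{equation}

\noindent{\it Step 2. Passing to Haar distributed $W_j$.}
Fix an adversary with $t$ queries. Formula \eqref{eq:accept} defines $p$ on all $N\times N$ matrices. If $V$ is unitary and $\|V-V'\|\le\eta\le1/t$, then $\|\mathcal O(V)-\mathcal O(V')\|\le\eta$, and hence
\begin{equation}\label{eq:lipschitz}
|p(V)-p(V')|\le(1+\eta)^{2t}-1=O(t\eta).
\end{equation}
Consequently, for all unitary $W_1,\dots,W_\lambda$, the quantity
\[
\widetilde p=p\big(\zeta\,\widetilde R(W_1)\cdots\widetilde R(W_\lambda)\big)
\]
differs from $p(U)$ by $O(t\lambda\delta)=O(2^{-2\lambda})$. In particular $|\widetilde p|\le2$. In each $W_j$ separately, $\widetilde p$ is a polynomial of degree at most $2t'$.

Condition on a window for which \eqref{eq:relative} holds. The $W_j$ are then independent, and we replace them one at a time by independent Haar distributed matrices. Each replacement changes $\E\,\widetilde p$ by at most $2\delta$. The excluded windows have probability at most $\delta$. Altogether, $\E\,p(U)$ changes by $O(2^{-2\lambda})$.

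\medskip\noindent{\it Step 3. The Haar case.}
Now let the $W_j$ be independent and Haar distributed. Let $R_j$ equal $1$ on the range of $A(W_j)$ and $-1$ on its orthogonal complement. By Lemma~\ref{lem:corner}, the $R_j$ are independent random reflections. Moreover, outside an event of probability $3\lambda e^{-N}=O(2^{-2\lambda})$, all singular values of all $A(W_j)$ lie in $[\sigma,1]$. In that case $B(W_j)$ has norm at most $\delta$ on the range of $A(W_j)$ and equals $1$ on the complement, so that $\|R(W_j)-R_j\|\le\pi\delta$. By \eqref{eq:lipschitz}, replacing every $R(W_j)$ by $R_j$ changes $\E\,p(U)$ by $O(2^{-2\lambda})$.

By Lemma~\ref{lem:reflections}, we may next replace $R_1\cdots R_\lambda$ by a Haar distributed $V\in\SU(N)$, at a cost of $e^3N^{4-\lambda/4}=O(2^{-2\lambda})$. On the unit circle, $z\mapsto p(zV)$ is a trigonometric polynomial of degree at most $2t<4N^2$. Its average over $\zeta$ therefore equals its average over the circle. For $z$ uniform on the circle, $zV$ is Haar distributed in $\UU(N)$. We conclude that the unitary \eqref{eq:final} satisfies
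\begin{equation}\label{eq:done}
\Big|\E\,p(U)-\int p\,\Big|=O(2^{-2\lambda}).
\end{equation}

\noindent{\it Step 4. The circuit.}
Let $d=\log_2(bN)\le4\lambda$. We read the window, the diagonal factors and $\zeta$ from disjoint parts of the table of $f$. All roots of unity involved have orders which are powers of two, so their distributions are exact.

For the permutations we use the Thorp shuffle; compare \cite{Zha}. One step of it is the map
\[
(x_1,\dots,x_d)\mapsto(x_2,\dots,x_d,\,x_1\oplus f'(x_2,\dots,x_d)),
\]
where $f'$ is a fresh part of the table of $f$. Morris \cite{Mor} proved that the total variation mixing time of this walk on the permutations of $\{0,1\}^d$ is polynomial in $d$. After $d^{O(1)}\log(1/\delta)=\lambda^{O(1)}$ steps it is thus within distance $\delta$ of the uniform distribution. We define $U_f$ by \eqref{eq:final}, with all $\lambda(k+1)$ permutations generated in this way. This adds at most $\lambda(k+1)\delta$ to \eqref{eq:done}, and (b) follows for $n_0$ large. The function $f$ has $O(\lambda)$ input bits, and each $W_j$ is implemented exactly by a circuit of size $\lambda^{O(1)}$.

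It remains to implement $R(W)$ from $W$. We use two results of Gily\'en, Su, Low and Wiebe \cite{GSLW}, on singular value transformation and on Hamiltonian simulation.
\begin{itemize}
\item If $A$ is a corner of a unitary $W$, and $\phi$ is an even real polynomial of degree $2s$ with $|\phi|\le1$ on $[-1,1]$, then $\phi(\sqrt{AA^*})$ is a corner of a circuit with $O(s)$ uses of $W$ and $W^*$.
\item If a self-adjoint $B$ is a corner of a circuit, and $0<\eta<1/2$, then a matrix within distance $\eta$ of $\exp(i\pi B)$ is a corner of a circuit with $O(\log(1/\eta))$ controlled uses of the first circuit and its inverse.
\end{itemize}
In both cases the number of further gates per use is linear in the number of qubits, and the rotation angles can be computed in time polynomial in the degree and the number of digits \cite{Haah}. A circuit whose corner is within $\eta$ of a unitary implements that unitary with error $\sqrt{2\eta}$. Taking $\eta=2^{-11\lambda}$ and composing the $\lambda$ factors, we implement $U_f$ with error $2^{-4\lambda}$ for every $f$. The total size is $s\lambda^{O(1)}=K\lambda^{O(1)}$, which proves (a). \qed

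\end{document}
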